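\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}

\def\cA{\mathscr{A}}
\def\cB{\mathscr{B}}
\def\cF{\mathscr{F}}
\def\cI{\mathscr{I}}
\def\cO{\mathscr{O}}
\def\cR{\mathscr{R}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\fH{\mathfrak{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}

\begin{document}
\title[Thresholds of very general abelian varieties]{The optimal bound for basepoint freeness thresholds of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(A,L)$ be a very general complex polarized abelian variety of dimension $g$ and of any type, and let $\beta(L)$ be its basepoint freeness threshold. Caucci's conjecture predicts that $\beta(L)^g\chi(L)\leq g^g/g!$, and Jiang proved this for all but finitely many primitive types in each dimension. We show that $\beta(L)^g\chi(L)\leq g$, except for an explicit finite list of primitive types in each dimension, and for those types we compute $\beta(L)$ exactly. The constant $g$ is optimal. Without excluding any type, the optimal constant is $2^{g-1}$.
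\end{abstract}
\maketitle

\section{Introduction}
We work over $\bC$. Ito \cite{I1} and Lozovanu \cite{Loz} asked whether Property $(N_p)$ for a polarized abelian variety follows from lower bounds on the degrees of its abelian subvarieties. Caucci proposed a stronger statement, in terms of the basepoint freeness threshold $\beta(L)$.

\begin{conj}\label{caucci}
Let $(A,L)$ be a polarized abelian variety and let $p\geq -1$. If $(L^d\cdot B)>(d(p+2))^d$ for every $d>0$ and every abelian subvariety $B\subseteq A$ of dimension $d$, then $\beta(L)<\frac1{p+2}$.
\end{conj}

In this paper we find the sharp form of this statement for very general $(A,L)$.

\subsection{$\bQ$-twisted sheaves}
Let $\mu_b$ be the multiplication by $b$ on $A$, and let $\cI_o$ be the ideal sheaf of the origin. Given a coherent sheaf $\cF$ and $t\in\bQ$, choose $b>0$ with $b^2t\in\bZ$. Following \cite{JP}, one says that $\cF\langle tL\rangle$ is IT$^0$ if $H^i(\mu_b^*\cF\otimes L^{b^2t}\otimes P)=0$ for all $i>0$ and all $P\in\Pic^0(A)$, and one sets
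$$\beta(L):=\inf\{t\in\bQ\mid \cI_o\langle tL\rangle\text{ is IT}^0\}.$$
We use the following facts (see \cite[Section 8]{JP}, \cite{C} and \cite[Lemma 3.4]{I2}), where $g=\dim A$.
\begin{itemize}
\item For rational $t>0$, one has $\beta(L)\leq t$ if and only if $H^1(\mu_b^*\cI_o\otimes L^{b^2t}\otimes P)=0$ for general $P$.
\item One has $\beta(L^n)=\beta(L)/n$ and $\chi(L)^{-1/g}\leq\beta(L)\leq 1$. Moreover $\beta(L)<1$ if and only if $L$ is basepoint free.
\item If $\beta(L)<\frac1{p+2}$, then $L$ satisfies $(N_p)$. Here $(N_{-1})$ means basepoint freeness.
\end{itemize}

Let $l=(d_1,\ldots,d_g)$, with $d_1\mid\cdots\mid d_g$, be a polarization type, and put $\chi:=d_1\cdots d_g$. The type is \emph{primitive} if $d_1=1$. We write $\beta(l)$ for the infimum of $\beta(L)$ over the moduli space $\cA_{g,l}$. Since $\beta$ is upper semicontinuous \cite[Theorem 3.1]{I3}, $\beta(l)$ is the threshold of a very general member of $\cA_{g,l}$, and $\beta(l)<t$ if and only if $\beta(L)<t$ for a general member.

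\subsection{Known results}
A very general $A$ is simple, so the inequality behind Conjecture \ref{caucci} reads $\beta(L)\leq n(L):=g/\sqrt[g]{(L^g)}$, that is,
\begin{equation}\label{jiang}
\beta(l)^g\chi\leq\frac{g^g}{g!}.
\end{equation}
The right-hand side grows like $e^g/\sqrt{2\pi g}$, whereas the general lower bound is $\beta(l)^g\chi\geq1$.

Ito \cite{I2} proved Conjecture \ref{caucci} for threefolds, and Jiang \cite{J1} proved it up to a factor $2$ in all dimensions. By cutting down log canonical centers, Jiang \cite{J2} established (\ref{jiang}) for $g=4,5$, and for all but finitely many primitive types in each dimension $g\geq6$.

Rojas \cite{R} studied the exact value of $\beta(1,d)$ through stability conditions. In higher dimensions, Ito \cite{I3,I4} bounded $\beta(l)$ by specializing to abelian varieties with a flag of abelian subvarieties. He showed in \cite{I4} that $\beta(l)<\frac12$ when $\chi>2^{2g-1}$, and that $\beta(l)^g\chi\to1$ when $d_g\to\infty$ with $d_1,\ldots,d_{g-1}$ fixed. In the other direction, Alvarado and Pareschi \cite{AP} found lower bounds for $\beta(L)$ which depend on the type and not only on $\chi$.

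\subsection{Main results}
If $d_1=\cdots=d_g$, then $\beta(l)=1/d_1$, and we put $\sigma(l):=0$. Otherwise let $a$ be the index with $d_a^g\leq\chi<d_{a+1}^g$, and put
$$h:=\prod_{i>a}\frac{d_i}{d_{a+1}},\qquad \sigma(l):=\frac1{d_{a+1}}\Big(1+\frac1h\Big).$$

\begin{theo}\label{thm1}
For every $g$ and every type $l$,
$$\max\Big\{\sigma(l),\ \sqrt[g]{1/\chi}\Big\}\ \leq\ \beta(l)\ \leq\ \max\Big\{\sigma(l),\ \sqrt[g]{g/\chi}\Big\}.$$
\end{theo}

The lower bound follows from \cite{AP}, and our contribution is the upper bound. Together they determine $\beta(l)$ for all types up to the factor $\sqrt[g]{g}$, which tends to $1$. The constant $g$ cannot be lowered for any $g\geq3$. Indeed, a polarization of type $l=(1,\ldots,1,g)$ has only $g$ sections, so that $\beta(l)=1=\sqrt[g]{g/\chi}$, while $\sigma(l)=2/g$.

Call $l$ \emph{exceptional} if $\sigma(l)^g\chi>g$. Theorem \ref{thm1} replaces $g^g/g!$ by $g$ in (\ref{jiang}) for all other types, and it gives $\beta(l)=\sigma(l)$ for the exceptional ones. This equality holds in a larger range, defined by a constant independent of $g$.

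\begin{theo}\label{thm2}
If $\sigma(l)^g\chi\geq\min\{g,9\}$, then $\beta(l)=\sigma(l)$.
\end{theo}

For example, if $l=(1,\ldots,1,n,\ldots,n)$ with $n\geq2$ and with $k\geq1$ entries equal to $1$, then $\beta(l)=2/n$ as soon as $2^g\geq9n^k$.

\begin{coro}\label{cor1}
In each dimension there are only finitely many exceptional primitive types. For every type,
$$\beta(l)^g\chi\leq2^{g-1},$$
and for $g\geq3$ equality holds exactly when $l$ is proportional to $(1,2,\ldots,2)$. In particular (\ref{jiang}) holds for all types, with strict inequality when $g\geq3$.
\end{coro}

\begin{coro}\label{cor2}
Let $p\geq-1$ and let $(A,L)$ be general of type $l$, with $\chi>g(p+2)^g$. Then $\beta(L)<\frac1{p+2}$ if and only if $\sigma(l)<\frac1{p+2}$. In particular, $L$ satisfies $(N_p)$ if no $d_i$ lies in the interval $(p+2,\,2p+4]$.
\end{coro}

\begin{rema}
By formula (\ref{hr}) below, the exceptional primitive types with $g\leq5$ are $(1,2,2)$; $(1,n,n,n)$ for $n=2,3$; $(1,n,n,n,n)$ for $2\leq n\leq6$; $(1,1,2,2,2)$; and $(1,3,3,3,6)$. The last one has threshold $\frac12$, and the others have threshold $2/d_g$.
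\end{rema}

We do not determine $\beta(l)$ exactly for every type, and our upper bounds say nothing about special members of $\cA_{g,l}$.

The proof follows Ito's method of flags, which turns the problem into one about integer sequences. In Section \ref{sec:general} we bound the loss caused by rounding in these sequences. Flags alone do not give the constant $g$ for primitive types whose threshold is close to $1$. For those we use a basepoint freeness statement, proved in Section \ref{sec:free} with the heat equation.

\section{Preliminaries}
\subsection{The lower bound}
The dual polarization $\hat L$ on $\Pic^0(A)$ has elementary divisors $\hat d_i=d_1d_g/d_i$, listed in reverse order. For rational $\nu>0$, let $\rho(\nu)$ be the rank of a simple semihomogeneous bundle of slope $\nu\hat L$. By Mukai's rank formula, recalled in \cite[Section 1]{AP}, $\rho(\nu)$ is the product of the denominators of the numbers $\nu\hat d_i$.

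\begin{theo}[{\cite[Theorem D]{AP}}]\label{AP}
Let $(A,L)$ be of type $l$. For every rational $\nu>\chi(\hat L)^{-1/g}$,
$$\beta(L)\geq\frac1{d_1d_g\nu}\Big(1+\frac1{\rho(\nu)}\Big).$$
\end{theo}

\begin{coro}\label{lower}
For every type, $\beta(l)\geq\sigma(l)$.
\end{coro}
\begin{proof}
We may assume that $d_1<d_g$. Take $\nu=d_{a+1}/(d_1d_g)$. Then $\nu\hat d_i=d_{a+1}/d_i$, so $\nu^g\chi(\hat L)=d_{a+1}^g/\chi>1$ and $\rho(\nu)=h$.
\end{proof}

\subsection{Flags of abelian subvarieties}
If $B\subset A$ is an abelian subvariety of codimension one, then by \cite[Lemma 4.3]{I2}
\begin{equation}\label{ito}
\beta(L)\leq\max\big\{\beta(L|_B),\ \chi(L|_B)/\chi(L)\big\}.
\end{equation}
In \cite[Section 4]{I4}, Ito deduced the next bound for $l=(1,\ldots,1,d)$, proved a restricted version for other types, and asked whether it holds in general.

\begin{prop}\label{flag}
Let $k_0,\ldots,k_g$ be positive integers with $k_0=k_g=1$. Then
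$$\beta(l)\leq\max_{1\leq i\leq g}\frac{k_{i-1}}{d_ik_i}.$$
\end{prop}
\begin{proof}
Let $\Lambda$ be a lattice with basis $\mathbf e_1,\ldots,\mathbf e_g,\mathbf f_1,\ldots,\mathbf f_g$. Let $E$ be the alternating form with $E(\mathbf e_i,\mathbf f_j)=d_i\delta_{ij}$ and $E(\mathbf e_i,\mathbf e_j)=E(\mathbf f_i,\mathbf f_j)=0$. Put $\mathbf e=\sum_{j=1}^gk_j\mathbf e_j$, $\Lambda_0=0$, and
$$\Lambda_i:=\langle\mathbf e,\mathbf e_1,\ldots,\mathbf e_{i-1},\mathbf f_1,\ldots,\mathbf f_i\rangle\qquad(1\leq i\leq g).$$
Since $k_g=1$, we have $\Lambda_g=\Lambda$, and each $\Lambda_i$ is a direct summand of $\Lambda$. The matrix pairing $\mathbf e_1,\ldots,\mathbf e_{i-1},\mathbf e$ with $\mathbf f_1,\ldots,\mathbf f_i$ is triangular. Hence $E|_{\Lambda_i}$ has Pfaffian $\pm k_id_1\cdots d_i\neq0$.

Let $W_i$ be the $E$-orthogonal of $\Lambda_{i-1}\otimes\bR$ in $\Lambda_i\otimes\bR$. Then $\Lambda\otimes\bR$ is the orthogonal sum of the planes $W_i$. Give each plane a complex structure for which $E$ is positive. Then $A=(\Lambda\otimes\bR)/\Lambda$ carries a polarization $L$ of type $l$, and $\Lambda_i$ defines an abelian subvariety $B_i$ of dimension $i$ with $\chi(L|_{B_i})=k_id_1\cdots d_i$. We have $\beta(L|_{B_1})=1/(k_1d_1)$, and we conclude by applying (\ref{ito}) to each $B_{i-1}\subset B_i$.
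\end{proof}

\begin{coro}\label{da}
If $d_1<d_g$, then $\beta(l)\leq1/d_a$.
\end{coro}
\begin{proof}
Take $k_i=\prod_{j\leq i}(d_a/d_j)$ for $i\leq a$, and $k_i=\prod_{j>i}(d_j/d_a)$ for $i>a$. The ratio $k_{i-1}/(d_ik_i)$ is $1/d_a$ for $i\neq a+1$, and it is $d_a^{g-1}/\chi\leq1/d_a$ for $i=a+1$.
\end{proof}

\subsection{Basepoint free polarizations}
Castelnuovo--Mumford regularity shows that thresholds cannot be slightly less than $1$.

\begin{lemm}\label{gap}
If $L$ is basepoint free, then $\beta(L)\leq\frac g{g+1}$.
\end{lemm}
\begin{proof}
Let $P,Q\in\Pic^0(A)$ with $Q\not\simeq P^g$. Then $L^g\otimes Q$ is $0$-regular with respect to the basepoint free line bundle $L\otimes P$. By \cite[Theorem 1.8.5]{Laz}, the map
$$H^0(L\otimes P)\otimes H^0(L^g\otimes Q)\to H^0(L^{g+1}\otimes P\otimes Q)$$
is onto. Thus, if $\Delta$ is the diagonal, a general twist of $\cI_\Delta\otimes(L\boxtimes L^g)$ by $\Pic^0(A\times A)$ has no $H^1$.

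This property is preserved under pull-back by an isogeny $\pi$, because $\pi_*\cO$ is a sum of torsion line bundles. Take $\pi(x,y)=(y+gx,y-x)$. Then $\pi^*\cI_\Delta=\mu_{g+1}^*\cI_o\boxtimes\cO_A$, and $\pi^*(L\boxtimes L^g)$ is algebraically equivalent to $L^{g(g+1)}\boxtimes L^{g+1}$. By the K\"unneth formula, $H^1(\mu_{g+1}^*\cI_o\otimes L^{g(g+1)}\otimes P)=0$ for general $P$.
\end{proof}

\section{Basepoints of general polarized abelian varieties}\label{sec:free}
The following statement is used only in Step 3 of the proof of Theorem \ref{thm1}. For $l=(1,\ldots,1,d)$ it is due to Debarre, Hulek and Spandaw \cite{DHS}. Primitive polarizations with $d_g\leq2$ always have basepoints (see \cite{NR}, or Corollary \ref{lower}).

\begin{prop}\label{free}
If $d_g\geq3$ and $\chi>g$, then a general polarization of type $l$ is basepoint free.
\end{prop}

We add the entries $1$ to the type one at a time. Degenerate theta functions and the difference map on double points are both used in \cite{DHS}. The use of the heat equation at singular points of divisors goes back to Andreotti and Mayer \cite{AM}.

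\subsection{Theta functions}
Let $l'=(\delta_1,\ldots,\delta_n)$ be a type, $D=\mathrm{diag}(\delta_1,\ldots,\delta_n)$ and $\chi=\det D$. For $\tau$ in the Siegel space $\fH_n$, the functions
$$\theta_c(z,\tau)=\sum_{\nu\in c+\bZ^n}\exp(\pi i\,{}^t\nu\tau\nu+2\pi i\,{}^t\nu z),\qquad c\in D^{-1}\bZ^n/\bZ^n,$$
form a basis of sections of a polarization of type $l'$ on $B_\tau=\bC^n/(\tau\bZ^n+D\bZ^n)$. We collect them in a vector $\vartheta(z,\tau)\in\bC^\chi$. For each symmetric matrix $(s_{jk})$, the heat equation says that the derivative of $\vartheta$ with respect to $\tau$ in the direction $(s_{jk})$ is $\frac1{4\pi i}\sum s_{jk}\partial_j\partial_k\vartheta$.

Let $\Psi$ be a holomorphic map from a complex manifold to $\bC^\chi$. We call a point \emph{good} for $\Psi$ if
\begin{itemize}
\item $\Psi$ and its first partial derivatives are linearly independent at this point; and
\item for some linear form $\xi$, the function $\xi\circ\Psi$ and its differential vanish at this point, and its Hessian there is nondegenerate.
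\end{itemize}
This does not depend on the local coordinates, and it is preserved under small perturbations of the point and of $\Psi$. We call $\tau$ \emph{free} if $\vartheta(\cdot,\tau)$ has no zero, and \emph{nodal} if $\vartheta(\cdot,\tau)$ has a good point.

The non-free $\tau$ form a closed analytic subset of $\fH_n$. The first condition above holds on the complement of an analytic subset of $\bC^n\times\fH_n$. Over this complement, the forms $\xi$ killing $\vartheta$ and its first derivatives in $z$ make up a vector bundle, on which the Hessian determinant is holomorphic. Hence, if one $\tau$ is nodal, the nodal $\tau$ form a dense open set. For the same reason, the good points of a nodal $\tau$ form a dense open subset of $B_\tau$.

\subsection{Double points}
\begin{lemm}\label{heat}
Assume that $\delta_n\geq3$ and that $l'$ admits a free period matrix and a nodal one. Then there are $\tau\in\fH_n$ and $b\in\bC^n$ such that $\vartheta(z,\tau)$ and $\vartheta(z+b,\tau)$ are linearly independent for all $z$.
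\end{lemm}
\begin{proof}
Let $S$ be the set of free $\tau$, and let $\cB\to S$ be the family of the $B_\tau$. The vector $\vartheta$ defines a finite map $\Phi:\cB\to\bP^{\chi-1}\times S$. Let $\cR$ be the fiber product of $\Phi$ with itself. Its components have dimension at most $n+\dim S$. By Baire's theorem, we can choose a nodal $\tau_0\in S$ such that $B:=B_{\tau_0}$ has $\End(B)=\bZ$, and such that all components of $\cR$ of dimension less than $n+\dim S$ have fibers of dimension less than $n$ over $\tau_0$.

Let $\varphi:B\to\bP^{\chi-1}$ be the induced map. We must show that the difference map $B\times_{\bP^{\chi-1}}B\to B$ is not onto. It suffices to show that it is constant on each $n$-dimensional component $\Gamma$. Both projections $\Gamma\to B$ are finite and surjective.

\textbf{Step 1.} Let $(z_0,z_0')\in\Gamma$ be a point such that $z_0$ and $z_0'$ are good and $\cR$ has dimension $n+\dim S$ at $(z_0,z_0',\tau_0)$. These conditions hold on a dense open subset of $\Gamma$. The map $\Phi$ is an embedding near $(z_0,\tau_0)$ and near $(z_0',\tau_0)$, and the two image germs coincide by the condition on $\cR$. So, locally,
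$$\vartheta(z,\tau)=\lambda(z,\tau)\,\vartheta(\psi(z,\tau),\tau),$$
where $\lambda$ and $\psi$ are holomorphic, $\lambda\neq0$, $\psi(z_0,\tau_0)=z_0'$, and $\gamma:=\partial_z\psi(z_0,\tau_0)$ is invertible.

Choose $f=\xi\circ\vartheta$ such that $f(\cdot,\tau_0)$ vanishes to order two at $z_0$, with nondegenerate Hessian $H$. Then $f(\cdot,\tau_0)$ also vanishes to order two at $z_0'$; let $H'$ be its Hessian there. Differentiating the identity twice in $z$ gives $H=\lambda\,{}^t\gamma H'\gamma$. Differentiating it once in $\tau$ and using the heat equation gives $H=\lambda H'$. Therefore $\det\gamma=\pm1$.

Let $\widetilde\Gamma$ be the normalization of $\Gamma$, with projections $p_1,p_2$ to $B$. We have shown that $p_1^*\omega=\pm p_2^*\omega$, where $\omega=dz_1\wedge\cdots\wedge dz_n$.

\textbf{Step 2.} Let $R\subset\widetilde\Gamma$ be a prime divisor. By Step 1, $p_1$ and $p_2$ have the same ramification index along $R$. On the other hand, let $Y$ be the normalization of $\varphi(B)$, and let $e_j$ be the ramification index of $B\to Y$ along $p_j(R)$. The field $\bC(\Gamma)$ is a compositum of two copies of $\bC(B)$ over $\bC(Y)$. By Abhyankar's lemma, the ramification index of $p_j$ along $R$ is $\mathrm{lcm}(e_1,e_2)/e_j$. These two numbers are coprime, so both are $1$.

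By purity of the branch locus, $p_1$ is \'etale. Hence $\widetilde\Gamma$ is an abelian variety, and $\Gamma$ is a translate of an abelian subvariety of $B\times B$. Since $\End(B)=\bZ$, the matrix $\gamma$ is a rational scalar, so $\gamma=\pm1$. Thus $\Gamma=\{(z,\pm z+w)\mid z\in B\}$ for some $w$.

\textbf{Step 3.} It remains to exclude the minus sign. Suppose that $\varphi(z)=\varphi(w-z)$ for all $z$, and let $v={}^t(0,\ldots,0,1)$. We have $\varphi(z+v)=M\varphi(z)$, where $M$ is the diagonal matrix with entries $\exp(2\pi ic_n)$. Then
$$\varphi(z+v)=M\varphi(w-z)=\varphi(w-z+v)=\varphi(z-v).$$
So $M^2$ is scalar, which contradicts $\delta_n\geq3$.
\end{proof}

\subsection{The proof of Proposition \ref{free}}
\begin{lemm}\label{step}
Under the assumptions of Lemma \ref{heat}, the type $(1,l')$ admits a free period matrix. If $\chi\geq n+3$, it also admits a nodal one.
\end{lemm}
\begin{proof}
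Fix $\tau$ and $b$, and write $\vartheta(z)=\vartheta(z,\tau)$. For real $T\gg0$, the matrix $\left(\begin{smallmatrix}iT&{}^tb\\ b&\tau\end{smallmatrix}\right)$ lies in $\fH_{n+1}$, and its theta vector of type $(1,l')$ is
$$\Theta_T(w,z)=\sum_{k\in\bZ}\exp(-\pi Tk^2+2\pi ikw)\,\vartheta(z+kb).$$
For $z$ in a bounded set, $\|\vartheta(z+kb)\|\leq\exp(C(k^2+1))$ for some constant $C$.

First take $\tau$ and $b$ as in Lemma \ref{heat}. Suppose that $\Theta_T(w_T,z_T)=0$ for a sequence $T\to\infty$. Translating by periods, we may assume that $z_T$ is bounded and $|\Imag w_T|\leq T/2+O(1)$. Passing to a subsequence, we may assume that $z_T\to z$ and that $\epsilon\Imag w_T\leq0$ for a fixed sign $\epsilon$. We may also assume that the bounded sequence $u_T=\exp(-\pi T+2\pi i\epsilon w_T)$ has a limit $u$. The coefficient of index $k=\epsilon j$ equals $\exp(-\pi T(j^2-j))u_T^j$, and for $j<0$ its modulus is at most $\exp(-\pi Tj^2)$. In the limit we get $\vartheta(z)+u\vartheta(z+\epsilon b)=0$, a contradiction. This proves the first assertion.

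Now let $\chi\geq n+3$; we choose $\tau$ and $b$ anew. In the coordinate $u=\exp(-\pi T+2\pi iw)$, the maps $\Theta_T$ converge locally uniformly on $\bC^*\times\bC^n$ to
$$\Psi(u,z)=\vartheta(z)+u\vartheta(z+b).$$
It suffices to make some point $(0,z)$ good for $\Psi$. Indeed, a nearby point with $u\neq0$ is then good for $\Psi$, and hence for $\Theta_T$ when $T\gg0$.

Take a nodal $\tau$ with $B_\tau$ simple, and a good point $z$. The sections singular at $z$ form a vector space $W$ of dimension $\chi-n-1\geq2$. A general $f\in W$ has a nondegenerate Hessian $H$ at $z$. By Bertini's theorem, its divisor has a component $X$ of multiplicity one which is not in the base locus of $W$. As $B_\tau$ is simple, $X$ is ample, so its Gauss map is dominant \cite[Section 4.4]{BL}. Hence at a general point $z'\in X$, the gradient $\eta$ of $f$ satisfies ${}^t\eta H^{-1}\eta\neq0$. Moreover $z'$ is not a basepoint of $W$, which means that $\vartheta(z')$ is not in the span of $\vartheta(z),\partial_1\vartheta(z),\ldots,\partial_n\vartheta(z)$.

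Put $b=z'-z$. Then $\Psi$ and its first derivatives are independent at $(0,z)$. The function $f(\cdot)+uf(\cdot+b)$ vanishes to order two there, with nondegenerate Hessian $\left(\begin{smallmatrix}0&{}^t\eta\\ \eta&H\end{smallmatrix}\right)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
Write $l=(1,\ldots,1,l_0)$, where all entries of $l_0$ are at least $2$. A polarization of type $l_0$ on a simple abelian variety $B$ is very ample. If the first entry is at least $3$, this is Lefschetz's theorem. Otherwise the polarization is a square $N^2$ with $h^0(N)\geq2$. Then $|N|$ has no fixed component, since $B$ is simple, and Ohbuchi's theorem applies (see \cite[Sections 4.3 and 4.5]{BL}).

The contact locus of a general tangent hyperplane is a linear space, and $B$ contains no line. So the dual variety of $B$ is a hypersurface, and a general singular hyperplane section has an ordinary double point \cite[Chapter 1]{GKZ}. Thus $l_0$ admits a period matrix which is free and nodal.

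We now apply Lemma \ref{step} repeatedly. A nodal period matrix has to be produced only when we pass from length $n$ to length $n+1\leq g-1$, and then $\chi\geq g+1\geq n+3$.
\end{proof}

\section{Very general polarized abelian varieties}\label{sec:general}
\subsection{Two integer sequences}
In this subsection we assume that $d_1<d_g$, and we fix a real number $t$ with
$$\sigma(l)\leq t<1/d_a.$$
Put $m=g-a$ and
$$x_i=\frac1{td_i}\quad(1\leq i\leq a),\qquad y_n=td_{g+1-n}\quad(1\leq n\leq m).$$
In both sequences each term is an integer multiple of the next one. The last terms $x:=x_a$ and $y:=y_m$ satisfy
$$x>1,\qquad y\geq1+\frac1h,\qquad xy=\frac{d_{a+1}}{d_a}\geq2.$$
We build the integers $k_i$ of Proposition \ref{flag} from both ends. Let $u_0=v_0=1$ and
$$u_i=\lceil x_iu_{i-1}\rceil,\qquad v_n=\lfloor y_nv_{n-1}\rfloor.$$
The loss due to rounding is measured by the nondecreasing sequences
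$$U_i=\frac{u_i}{x_1\cdots x_i},\qquad V_n=\frac{y_1\cdots y_n}{v_n},\qquad U_0=V_0=1.$$

\begin{lemm}\label{criterion}
If $\beta(l)>t$, then $t^g\chi<U_aV_{m-1}$ and $t^g\chi<U_{a-1}V_m$.
\end{lemm}
\begin{proof}
Put $k_i=u_i$ for $i\leq a$ and $k_i=v_{g-i}$ for $i>a$. If $u_a\leq v_m$, then $k_{i-1}\leq td_ik_i$ for all $i$, and $\beta(l)\leq t$ by Proposition \ref{flag}. So $u_a\geq v_m+1$. It follows that $y_mv_{m-1}<u_a$ and $v_m<x_au_{a-1}$. We conclude by the identities
$$t^g\chi=\frac{y_1\cdots y_m}{x_1\cdots x_a}=U_aV_{m-1}\,\frac{y_mv_{m-1}}{u_a}=U_{a-1}V_m\,\frac{v_m}{x_au_{a-1}}.$$
\end{proof}

We first estimate $V_n$; this is where the condition $t\geq\sigma(l)$ enters. It is convenient to extend the sequences by setting $y_n=y$ for $n>m$, and to put $V_\infty=\sup_nV_n$. Let $\kappa=1/(y-1)$, so that $\kappa\leq h$. Write $y_n=c_ny$. The $c_n$ are positive integers with product $h$. Let $m_0$ be the number of those that are at least $2$.

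For $n\leq m_0$ we have $v_n\geq c_nv_{n-1}$, so $v_{m_0}\geq h\geq\kappa$. For $n>m_0$ we have $v_n=v_{n-1}+\lfloor v_{n-1}/\kappa\rfloor$. Hence \emph{the sequence $v_n$ is strictly increasing}. Moreover,
\begin{equation}\label{start}
v_{m_0}\geq\lfloor hy\rfloor\geq h+1\qquad\text{if }m_0\geq1.
\end{equation}
Since $y_{n+1}\kappa\geq\kappa+1$, we also have $v_{n+1}-\kappa\geq y_{n+1}(v_n-\kappa)$. Therefore
\begin{equation}\label{tail}
V_\infty\leq\frac{y_1\cdots y_n}{v_n-\kappa}\qquad\text{whenever }v_n>\kappa.
\end{equation}

\begin{lemm}\label{down}
We have $V_n\leq(n+2)/2$ for all $n$. Moreover:
\begin{itemize}
\item[(1)] if $y\geq2$, then $V_\infty\leq2$;
\item[(2)] if $\frac32\leq y<2$, then $V_\infty\leq3$, and if $\frac85\leq y<2$, then $V_\infty\leq4/y$;
\item[(3)] in all cases, $V_\infty<2e$.
\end{itemize}
\end{lemm}
\begin{proof}
As $v_n\geq n+1$, we have $V_n/V_{n-1}<(v_n+1)/v_n\leq(n+2)/(n+1)$. This gives the first assertion.

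(1) Here $\kappa\leq1$, and we use (\ref{tail}) with $n=1$. If $y_1\geq3$, then $V_\infty\leq y_1/(\lfloor y_1\rfloor-1)\leq2$. If $y_1<3$, then $y_1=y$ and $V_\infty\leq y(y-1)/(2y-3)$. This is at most $2$ because $(y-2)(y-3)\leq0$.

(2) Here $1<\kappa\leq2$, so $h\geq2$ and $c_1\geq2$. We claim that $2(v_1-\kappa)\geq c_1(3-\kappa)$. For $c_1=2$ this is an equality, since $v_1=3$. For $c_1\geq3$ it follows from $2v_1\geq3c_1-1$ and $(c_1-2)\kappa\geq1$. Now (\ref{tail}) gives
$$V_\infty\leq\frac{2y}{3-\kappa}=\frac{2y(y-1)}{3y-4}.$$
This is at most $3$ when $(2y-3)(y-4)\leq0$, and at most $4/y$ when $(y-2)(y^2+y-4)\leq0$. These inequalities hold in the stated ranges.

(3) We may assume that $y<2$, so $m_0\geq1$. The numbers $y_1,\ldots,y_{m_0}$ are integer multiples of $y_{m_0}\geq2$. The proof of (1), applied to this shorter sequence, gives $V_{m_0}\leq2$. Put $w=v_{m_0}$, $j=\lfloor\kappa\rfloor$ and $s=\kappa-j$. We have $v_{m_0+j}\geq w+j$, and $w\geq\kappa+1$ by (\ref{start}). By (\ref{tail}) and Bernoulli's inequality,
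$$V_\infty\leq\frac{2wy^j}{w-s}\leq2y^j\Big(1-\frac s{\kappa+1}\Big)^{-1}\leq2y^j\Big(1-\frac1{\kappa+1}\Big)^{-s}=2y^\kappa<2e.$$
\end{proof}

We turn to $U_i$. The sequence $u_i$ is strictly increasing, so $u_i\geq i+1$. From $u_i-1<x_iu_{i-1}$ we get
\begin{equation}\label{upstep}
U_i<\frac{u_i}{u_i-1}\,U_{i-1}\qquad\text{and}\qquad U_i<U_{i-1}+\frac1{x_1\cdots x_i}.
\end{equation}
In particular, for $0\leq j\leq a$,
\begin{equation}\label{upeasy}
U_j\leq j+1\qquad\text{and}\qquad U_j<\frac x{x-1}.
\end{equation}

\begin{lemm}\label{up}
Let $2\leq j\leq a$.
\begin{itemize}
\item[(1)] If $x_1\neq x$, then $U_j-2\leq(j-1)/(2x)$.
\item[(2)] If $x\geq\frac54$, then $U_j-2\leq(j-1)/3$.
\item[(3)] If $x>\frac43$, then $U_j-2\leq(j-1)/(2e)$.
\end{itemize}
\end{lemm}
\begin{proof}
We use (\ref{upstep}) throughout. Note that either $x_1\geq2x>2$, or all the $x_i$ are equal to $x$.

(1) We have $U_j\leq1+j/(2x)\leq2+(j-1)/(2x)$.

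(2) We first check that $U_2\leq2$. If $x_1>2$, then $u_1\geq3$ and $u_2\geq4$, so $U_2\leq\frac32\cdot\frac43=2$. If $x_1\leq2$, then $U_2=3/x^2\leq\frac{48}{25}$ for $x\leq\frac32$, and $U_2=4/x^2<\frac{16}9$ for $x>\frac32$.

Thus $U_j-2\leq\sum_{i=3}^j(4/5)^i$. For $j=3,4,5$ this sum is less than $0.52$, $0.93$, $1.25$ respectively, and all later terms are less than $\frac13$.

(3) The case $j=2$ follows from $U_2\leq2$. For $j\geq3$, we first check that $U_3<2.16$. If $x_1>2$, then $U_3<1+\frac12(1+\frac34+\frac9{16})=\frac{69}{32}$. If $x_1\leq2$, then $U_3=5/x^3<\frac{135}{64}$ for $x\leq\frac32$, and $U_3<\frac{16}9+\frac8{27}=\frac{56}{27}$ for $x>\frac32$.

Thus $U_j-2<0.16+\sum_{i=4}^j(3/4)^i$. For $j=4,5$ this is less than $0.48$, $0.72$ respectively, and all later terms are less than $0.18$. Hence $U_j-2<0.18(j-1)$, and $0.18<1/(2e)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}
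The lower bound follows from Corollary \ref{lower} and from $\beta(L)\geq\chi^{-1/g}$. For the upper bound we may assume that $d_1<d_g$. Multiplying $l$ by an integer divides both sides by that integer, so we may also assume that $d_1=1$. Let
$$t=\max\big\{\sigma(l),\sqrt[g]{g/\chi}\big\},$$
and suppose that $\beta(l)>t$. By Corollary \ref{da} we have $t<1/d_a$, so the previous subsection applies. Note that $t^g\chi\geq g$.

\textbf{Step 1.} If $m=1$, then Lemma \ref{criterion} and (\ref{upeasy}) give $g<U_a\leq a+1=g$, which is absurd. So $m\geq2$, and $j:=a-1$ satisfies $j\leq g-3$. Lemma \ref{criterion} gives
\begin{equation}\label{fail}
U_jV_m>g.
\end{equation}
By Lemma \ref{down}, $g=j+1+m\geq j-1+2V_m$. Therefore
\begin{equation}\label{fail2}
(U_j-2)V_m>j-1.
\end{equation}
This is impossible for $j=0$ and for $j=1$, since $U_0=1$, $U_1\leq2$ and $V_m\geq1$. So $j\geq2$.

\textbf{Step 2.} We now use $xy\geq2$. If $y<\frac32$, then $x>\frac43$, and Lemmas \ref{down}(3) and \ref{up}(3) contradict (\ref{fail2}). Thus $y\geq\frac32$, and $V_m\leq3$ by Lemma \ref{down}. Then (\ref{fail2}) and Lemma \ref{up}(2) force $x<\frac54$. Hence $y>\frac85$, and Lemma \ref{down} gives
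\begin{equation}\label{V2x}
V_m\leq\max\{2,4/y\}\leq2x.
\end{equation}
By (\ref{fail2}) and Lemma \ref{up}(1), we must have $x_1=x$. That is, $d_1=\cdots=d_a=1$, and all the $x_i$ are equal to $x=1/t$.

\textbf{Step 3.} Since $t<1$, we have $\chi>g$ and $\sigma(l)<1$. The second inequality implies $d_g\geq3$, because $\sigma(l)=1$ when $d_g=2$. By Proposition \ref{free} and Lemma \ref{gap}, $t<\beta(l)\leq\frac g{g+1}$. Hence
$$1+\frac1g<x<\frac54.$$

\textbf{Step 4.} We show that $xU_j\leq g/2$, which contradicts (\ref{fail}) and (\ref{V2x}). Let $n=\lfloor1/(x-1)\rfloor\geq4$. Then $u_i=i+1$ for $i\leq\min\{n,a\}$.

If $j\leq n$, Bernoulli's inequality and $j\leq g-3$ give
$$xU_j=\frac{j+1}{x^{j-1}}\leq\frac{g(j+1)}{g+j-1}\leq\frac g2.$$

If $j>n$, put $q=1+\frac1{n+1}$, so that $x>q$. As $n\geq4$, we have
$$q^n\geq1+\frac n{n+1}+\frac{n(n-1)}{2(n+1)^2}\geq2.$$
By (\ref{upstep}),
$$xU_j\leq\frac{n+1}{x^{n-1}}+\frac{j-n}{x^n}\leq\frac{n+2}{q^n}+\frac{j-n}{q^n}\leq\frac{j+2}2<\frac g2.$$
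This completes the proof.\qed

\subsection{The proof of Theorem \ref{thm2}}
Let $t=\sigma(l)$. If $t^g\chi\geq g$, we conclude by Theorem \ref{thm1}. If $t\geq1/d_a$, we conclude by Corollaries \ref{lower} and \ref{da}. So assume that $t^g\chi\geq9$ and $t<1/d_a$. By Corollary \ref{lower} and Lemma \ref{criterion}, it suffices to show that $U_aV_\infty\leq9$. We now have $y=1+1/h$ and $\kappa=h$.

If $h=1$, then all the $y_n$ are equal to $2$, so $V_\infty=1$. Since $2x$ is an integer and $x>1$, we have $x\geq\frac32$. Then $U_a<3$ by (\ref{upeasy}).

Let $h\geq2$. Then $x\geq2h/(h+1)$, so $U_a<2h/(h-1)$ by (\ref{upeasy}). For $n=m_0+h-1$ we have $y_1\cdots y_n=hy^n$, and $v_n\geq2h$ by (\ref{start}). Hence (\ref{tail}) gives
$$U_aV_\infty<\frac{2h}{h-1}\Big(1+\frac1h\Big)^{h+m_0-1},\qquad\text{where }2^{m_0}\leq h.$$
For $h=2,3,4$ the right-hand side is at most $9$, $\frac{64}9$, $\frac{3125}{384}$ respectively. For $h\geq5$ we use $m_0-1\leq2^{m_0-2}\leq h/4$, and we bound it by $\frac52e^{5/4}$. All these numbers are at most $9$.\qed

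\subsection{The proofs of Corollaries \ref{cor1} and \ref{cor2}}
Both statements are clear when $d_1=d_g$, so we assume that $d_1<d_g$.

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $r=\prod_{i\leq a}(d_{a+1}/d_i)$. Then $h/r=\chi/d_{a+1}^g<1$, so $r\geq h+1$ and
\begin{equation}\label{hr}
\sigma(l)^g\chi=\frac hr\Big(1+\frac1h\Big)^g\leq\Big(1+\frac1h\Big)^{g-1}\leq2^{g-1}.
\end{equation}
If $l$ is exceptional, then (\ref{hr}) bounds first $h$ and then $r$ in terms of $g$. Since $d_g/d_1\leq hr$, the finiteness follows.

Equality holds throughout (\ref{hr}) exactly when $h=1$ and $r=2$, that is, when $l$ is proportional to $(1,2,\ldots,2)$. We conclude by Theorem \ref{thm1} and the inequalities
$$g\leq2^{g-1}\leq\prod_{k=1}^{g-1}\Big(1+\frac1k\Big)^k=\frac{g^g}{g!},$$
which are both strict for $g\geq3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We have $\sqrt[g]{g/\chi}<\frac1{p+2}$, so the equivalence follows from Theorem \ref{thm1}. Moreover $d_{a+1}>\sqrt[g]{\chi}>p+2$. If no $d_i$ lies in $(p+2,2p+4]$, then $d_{a+1}>2p+4$, and so $\sigma(l)\leq2/d_{a+1}<\frac1{p+2}$.
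\end{proof}

\end{document}
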